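\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\AA}{\mathbb{A}}
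\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\co}{\colon}
\newcommand{\ol}{\overline}
\renewcommand{\hat}{\widehat}
\newcommand{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title{A linear slice theorem for algebraic stacks without reductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth algebraic stack with affine stabilizers, over an algebraically closed field of characteristic zero, is smooth-locally at every point the quotient of a linear representation by the stabilizer. The stabilizer need not be reductive. In every characteristic the same holds flat-locally, and in characteristic $p$ the smooth-local statement holds exactly for linearly reductive stabilizers. We also prove a tubular neighborhood theorem, and we deduce a slice theorem for actions of arbitrary linear algebraic groups.
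\end{abstract}

\maketitle

\section{Introduction}

The simplest smooth stacks with a prescribed stabilizer $G$ are the quotients $[V/G]$ of linear representations. A slice theorem says that these examples account for the local geometry of all others. Luna \cite{luna} proved such a theorem for closed orbits of reductive groups on affine varieties, and Alper, Hall and Rydh \cite[Thm.~1.2]{AHR} proved it for algebraic stacks at smooth points with linearly reductive stabilizer. Unstable vector bundles, Fano manifolds with unipotent automorphisms and wild actions of finite groups all fall outside this range. In these settings there are actions that cannot be linearized even formally. We show that they become linear once extra variables are allowed.

Fix an algebraically closed field $k$. Let $\cX$ be an algebraic stack over $k$ and let $x\in\cX(k)$ have stabilizer $G_x$. A \emph{linear chart} of $\cX$ at $x$ is a diagram
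\[
\xymatrix@C+4mm{\bigl([V/G_x],0\bigr) & \bigl([W/G_x],w\bigr)\ar[l]\ar[r]^-f & (\cX,x)}
\]
in which $V$ is a finite-dimensional representation of $G_x$, the left arrow comes from an equivariant \'etale morphism $W\to V$ with $W$ quasi-affine, $w$ is a fixed point over $0$, and $f$ restricts on $[w/G_x]=BG_x$ to the inclusion of the residual gerbe. The chart is \emph{\'etale}, \emph{smooth} or \emph{flat} if $f$ is. In this language, \cite[Thm.~1.2]{AHR} provides an \'etale linear chart when $G_x$ is linearly reductive. Our main result is the following.

\begin{theorem}\label{T:smooth}
Suppose that $k$ has characteristic zero. Let $\cX$ be a quasi-separated algebraic stack with affine stabilizers, locally of finite type over $k$. Then $\cX$ has a smooth linear chart at every smooth point $x\in\cX(k)$.
\end{theorem}

Thus all the nonlinearity of a smooth stack at $x$ can be moved into a smooth morphism, without giving up any part of the stabilizer. In positive characteristic, the correct statement is flat-local.

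\begin{theorem}\label{T:flat}
Let $k$ have any characteristic. Let $\cX$ be a quasi-separated algebraic stack with affine stabilizers, locally of finite type over $k$. Then $\cX$ has a flat linear chart at every smooth point $x\in\cX(k)$. One can arrange that $W$ is affine and that $f$ is smooth on a dense open substack.
\end{theorem}

The stabilizer here may be any affine group scheme of finite type, reduced or not. A flat morphism between smooth stacks is syntomic, and one cannot do better:

\begin{theorem}\label{T:sharp}
Suppose that $k$ has characteristic $p>0$, and let $G$ be an affine group scheme of finite type over $k$ that is not linearly reductive. Then there is an action of $G$ on an affine space $Y$, fixing the origin, such that $[Y/G]$ has no smooth linear chart at the origin.
\end{theorem}

It is asked in \cite[\S1.2]{AHR} what remains of the local structure theory for reductive stabilizers in characteristic $p$, and for non-reductive stabilizers. For linear models, the three theorems above settle the smooth-local and flat-local questions for every affine stabilizer.

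We deduce Theorem~\ref{T:smooth} from a global statement, in which the residual gerbe is replaced by a substack.

\begin{theorem}\label{T:tubular}
Let $k$ and $\cX$ be as in Theorem~\ref{T:smooth}. Let $\cZ$ be a locally closed substack of the smooth locus of $\cX$, isomorphic to $[Z/\GL_n]$ with $Z$ a smooth quasi-projective scheme. Then there exist a vector bundle $\cV\to\cZ$ and a diagram
\[
\xymatrix{\cV & \cW\ar[l]_-{g}\ar[r]^-f & \cX}
\]
such that
\begin{enumerate}
\item $g$ is \'etale, quasi-affine, stabilizer preserving, and an isomorphism over the zero section; and
\item $f$ is smooth, and restricts on the zero section to the inclusion $\cZ\to\cX$.
\end{enumerate}
\end{theorem}

Theorems~\ref{T:smooth}, \ref{T:flat} and~\ref{T:tubular} come with a supplement, needed for group actions. Put $\cZ=BG_x$ in the first two.
\begin{itemize}
\item[$(*)$] \emph{If a retraction $r\co\cX\to\cZ$ of the inclusion is given, then $f$ can be chosen to be a morphism over $\cZ$.}
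\end{itemize}

Linear reductivity enters the argument of \cite{AHR} twice: it kills the obstructions to building $f$ formally, and it gives the coherent completeness that makes a formal morphism effective. We obtain both from positivity. The proof of Theorem~\ref{T:tubular} has three steps.
\begin{enumerate}
\item Compactify $\cZ$ to $\ol{\cZ}=[\ol Z/\GL_n]$ with $\ol Z$ projective. For $\cZ=BG$ this means compactifying the homogeneous space $\GL_n/G$.
\item Enlarge $\cX$ to a smooth stack $\ol{\cX}$ containing $\ol{\cZ}$. No presentation of $\cX$ is available for this. We glue $\ol{\cZ}$ to $\cX$ by a Ferrand pushout, approximate the result by a stack of finite type, and remove the singularities by a dilatation.
\item Map a sufficiently negative vector bundle on $\ol{\cZ}$ to $\ol{\cX}$. Serre vanishing kills the obstructions, and the contraction of the zero section gives coherent completeness. Tannaka duality and Artin approximation then apply as in \cite{AHR}.
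\end{enumerate}
For Theorem~\ref{T:flat} we first construct $f$ on an open subset of a representation where the group acts freely. A second Ferrand pushout extends it across the complement, and iterating the construction makes it flat.

Several of these ideas are classical for schemes or complex spaces. The use of negative bundles goes back to Grauert \cite{grauert}. Smoothing by dilatation is in the tradition of N\'eron, Tougeron \cite{tougeron} and Elkik \cite{elkik}. The morphism $f$ is a local analogue of a dominating spray, and the iteration in Theorem~\ref{T:flat} is modeled on Gromov's composed sprays \cite{gromov}.

The closest earlier results for stacks retain only a linearly reductive subgroup $H\subseteq G_x$. These are the smooth charts $[\Spec A/H]\to\cX$ of \cite[Thm.~1.1]{AHR}, their relative and syntomic versions \cite{AHR2,AHHR}, and the flat linear charts of Bergh and Rydh \cite[Thm.~8.1]{BR} for finite linearly reductive $H$. Neighborhoods of cohomologically affine quotient substacks are constructed in \cite[Thm.~1.3]{AHHR}.

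\subsection{Some remarks on the hypotheses}

\begin{example}
Theorem~\ref{T:smooth} fails for \'etale charts. Let $\GG_a$ act on $\PP^1$ by $t\cdot y=y/(1+ty)$. The action on the tangent space at $0$ is trivial, while the generic stabilizer of $[\PP^1/\GG_a]$ is trivial. Hence there is no \'etale linear chart at $0$. On the other hand, let $\GG_a$ act on $V=k^2$ by $t\cdot(a,b)=(a+tb,b)$. Then $y=b/(1+a)$ defines a smooth equivariant morphism $V\setminus\{(-1,0)\}\to\PP^1$.
\end{example}

\begin{example}
In Theorem~\ref{T:tubular} one cannot take $\cV$ to be the normal bundle, even for varieties. For a conic in $\PP^2$, the normal sequence $0\to\oh(2)\to\oh(3)^{2}\to\oh(4)\to0$ does not split.
\end{example}

\begin{example}
The stabilizers near $x$ must be affine in Theorem~\ref{T:smooth}. As in \cite[Ex.~1.5]{AHR}, let $\mathcal E\to C$ be a separated group scheme over a smooth curve, generically an elliptic curve, with fiber $\GG_m$ at $x$. Given a smooth linear chart of $B\mathcal E$ at $x$, the fixed locus $W^{\GG_m}$ would be smooth over $C$. This would deform the identity of $\GG_m$ to a homomorphism from $\GG_m$ to an elliptic curve.
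\end{example}

Our results concern smooth points, as any statement about linear models must. They do not address the conjecture \cite[Conj.~6.15]{AHL} that a point with reductive stabilizer has a possibly nonlinear \'etale neighborhood $[\Spec A/\GL_n]$.

\subsection{Applications}
Section~\ref{S:applications} contains
\begin{enumerate}
\item a slice theorem for actions of arbitrary linear algebraic groups on smooth algebraic spaces, at arbitrary orbits (\S\ref{A:luna});
\item equivariant versal deformations with linear base for unobstructed objects with non-reductive automorphism group (\S\ref{A:versal}); and
\item the extension of vector bundles from a substack to a smooth neighborhood (\S\ref{A:bundles}).
\end{enumerate}

\subsection{Leitfaden}
Section~\ref{S:tools} recalls the results that we use and proves coherent completeness for negative bundles. Theorems~\ref{T:smooth} and~\ref{T:tubular} are proved in Section~\ref{S:zero}, and Theorems~\ref{T:flat} and~\ref{T:sharp} in Section~\ref{S:p}. These two sections are independent of each other.

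\subsection{Notation}
All algebraic stacks are quasi-separated and defined over $k$. Representations are finite-dimensional. The $n$th infinitesimal neighborhood of a given closed substack of $\cX$ is written $\cX^{[n]}$. A noetherian stack $\cX$ is \emph{coherently complete} along this substack if $\Coh(\cX)\to\varprojlim\Coh(\cX^{[n]})$ is an equivalence.

A morphism between smooth stacks is smooth at a $k$-point if and only if it is surjective on tangent spaces there. In particular, a retraction as in $(*)$ is smooth along $\cZ$.

\section{Pushouts and coherently complete stacks}\label{S:tools}

\subsection{Ferrand pushouts and approximation}

\begin{theorem}[{\cite[Thm.~1.8]{AHHR}}]\label{T:ferrand}
Let $\cX_0\to\cX$ be a closed immersion and $\cX_0\to\cY_0$ an affine morphism of quasi-separated algebraic stacks. Then the pushout $\cP$ exists among quasi-separated algebraic stacks. It is geometric: $\cY_0\to\cP$ is a closed immersion, $\cX\to\cP$ is affine, and $\oh_{\cP}=\oh_{\cY_0}\times_{\oh_{\cX_0}}\oh_{\cX}$. If $\cX_0$, $\cX$ and $\cY_0$ are affine schemes, then so is $\cP$.
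\end{theorem}

Our pushouts will not be noetherian, so we need the following.

\begin{theorem}[{\cite[Thm.~A and Cor.~C]{rydh-absolute}}]\label{T:approx}
A quasi-compact and quasi-separated algebraic stack $\cP$ over $k$ admits an affine morphism to an algebraic stack of finite presentation over $k$.
\end{theorem}

Writing the direct image of $\oh_{\cP}$ as the union of its finitely generated subalgebras, we get $\cP=\varprojlim\cY_\lambda$, where $\cY_\lambda$ is of finite type and $\cP\to\cY_\lambda$ is affine and schematically dominant. For any such limit, morphisms from $\cP$ to a stack locally of finite presentation, and $2$-isomorphisms between them, descend to some $\cY_\lambda$ \cite[App.~B]{rydh-noetherian}.

\subsection{Formal morphisms}\label{S:formal}
We use three facts, each of which is also used in \cite{AHR}.

\emph{Deformation theory} (\cite{olsson}; see also the proof of \cite[Prop.~A.14]{AHR}). Let $\cX\to\cB$ be smooth, let $h\co\cS\to\cX$ be a representable $\cB$-morphism, and put $T=(\mathsf Lh^*L_{\cX/\cB})^\vee$. This is a perfect complex of amplitude $[-1,0]$. Given a square-zero extension of $\cS$ over $\cB$ with ideal $J$, the obstruction to extending $h$ lies in $\HH^1(\cS,T\otimes^{\mathsf L}J)$. If it vanishes, the isomorphism classes of extensions form a torsor under $\HH^0(\cS,T\otimes^{\mathsf L}J)$.

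\emph{Tannaka duality} (\cite{HR}, \cite[Cor.~2.8]{AHR}). Let $\cS$ be an excellent stack with affine stabilizers, coherently complete along a closed substack, and let $\cX$ be a noetherian stack with affine stabilizers. Then $\Hom(\cS,\cX)\to\varprojlim\Hom(\cS^{[n]},\cX)$ is an equivalence of groupoids. Applying this also to a noetherian base $\cB$ with affine stabilizers gives the same statement for $\cB$-morphisms.

\emph{Completeness of invariants} (\cite[Thm.~1.3]{AHR}). Let a linearly reductive group $\Gamma$ act on a noetherian $k$-algebra $A$, fixing a maximal ideal $\fm$, with $A^\Gamma$ a complete local ring. Then $[\Spec A/\Gamma]$ is coherently complete along the closed point. In particular, for every finitely generated equivariant $A$-module $M$,
\begin{equation}\label{E:invariants}
M^\Gamma=\varprojlim\,(M/\fm^nM)^\Gamma .
\end{equation}

\subsection{Negative vector bundles}\label{S:negative}
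Let $\Gamma$ be a linearly reductive group acting on an integral projective variety $\ol Z$. Let $\cL$ be a linearized very ample line bundle on $\ol Z$ and let $E$ be a representation of $\Gamma$. Consider the total space of $E\otimes\cL^{-1}$ and its ring of functions:
\[
\ol V=\Spec_{\ol Z}\Sym(E^\vee\otimes\cL),\qquad
S=\bigoplus_{n\ge0}\Sym^nE^\vee\otimes H^0(\ol Z,\cL^n).
\]
The graded ring $S$ is finitely generated and $S_0=k$. Since $S_1$ generates $E^\vee\otimes\cL$, the morphism $\ol V\to\ol Z\times\Spec S$ is a closed immersion, and $S_+$ generates the ideal $\cI$ of the zero section. So $\ol V$ is projective over $S$, and $\cL$ is relatively ample. Let $R=S^\Gamma$ and let $\hat R$ be its completion at $R_+$.

\begin{proposition}\label{P:complete}
The stack $\hat{\cV}=[(\ol V\otimes_R\hat R)/\Gamma]$ is coherently complete along the zero section $[\ol Z/\Gamma]$.
\end{proposition}

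\begin{proof}
We combine \eqref{E:invariants} with the proof of Grothendieck's existence theorem. Put $A=S\otimes_R\hat R$, $\fm=S_+A$ and $\hat V=\ol V\otimes_R\hat R$. Then $A$ is noetherian, $A^\Gamma=\hat R$, and $\hat V$ is projective over $A$. The zero section has the same infinitesimal neighborhoods in $\hat V$ as in $\ol V$. Call a vector bundle on $\hat{\cV}$ \emph{standard} if it has the form $E'\otimes\cL^{-d}$ with $E'$ a representation. Every coherent sheaf on $\hat{\cV}$ is a quotient of a standard bundle.

By taking presentations, full faithfulness reduces to the statement that
\[
H^0(\hat V,\cF)^\Gamma=\varprojlim H^0(\hat V,\cF/\cI^n\cF)^\Gamma
\]
for every equivariant coherent sheaf $\cF$. The $A$-module $M=H^0(\hat V,\cF)$ is finitely generated. By the theorem on formal functions \cite[III.4.1.7]{EGA}, the equivariant maps $M/\fm^nM\to H^0(\hat V,\cF/\cI^n\cF)$ form an isomorphism of pro-systems. Now take invariants and apply \eqref{E:invariants}.

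For essential surjectivity, let $\{\cF_n\}$ be a compatible system, and put $\cF_{-1}=0$. The sheaf $\mathcal G=\bigoplus_n\ker(\cF_n\to\cF_{n-1})$ is a module over $\Sym(E^\vee\otimes\cL)$ generated by $\cF_0$, so it is a coherent sheaf on $\ol V$. For $d\gg0$, we have $H^1(\ol Z,\mathcal G\otimes\cL^d)=0$ and $\cF_0\otimes\cL^d$ is globally generated. The maps
\[
H^0(\cF_{n+1}\otimes\cL^d)\to H^0(\cF_n\otimes\cL^d)
\]
are then surjections of representations, so they split equivariantly. With $E'=H^0(\cF_0\otimes\cL^d)$ we obtain compatible maps $E'\otimes\cL^{-d}\to\cF_n$, which are surjective by Nakayama's lemma. Compatible systems form an abelian category \cite[\S3.2]{HR}. Repeating the argument for the kernel presents $\{\cF_n\}$ as the cokernel of a map between the completions of two standard bundles. This map comes from $\hat{\cV}$ by full faithfulness, and its cokernel is the required sheaf.
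\end{proof}

\section{Proofs of Theorems~\ref{T:smooth} and~\ref{T:tubular}}\label{S:zero}

In this section $k$ has characteristic zero and $\Gamma=\GL_n$. To prove Theorem~\ref{T:tubular} we may treat the connected components of $\cZ$ separately and shrink $\cX$ around $\cZ$. So we assume that $Z$ is connected, that $\cX$ is smooth and of finite type, and that $\cZ$ is closed in $\cX$. Let $\cC$ be the conormal bundle of $\cZ$.

\subsection{Compactifying the substack}

\begin{lemma}\label{L:compactify}
There is a smooth projective $\Gamma$-variety $\ol Z$, containing $Z$ as the complement of an invariant effective Cartier divisor $\Delta$, such that $\cC$ extends to an equivariant vector bundle $\ol{\cC}$ on $\ol Z$. It carries a linearized ample line bundle.
\end{lemma}

\begin{proof}
On a normal $\Gamma$-variety, every line bundle has a linearizable power \cite{sumihiro}. This gives the last claim, and also an equivariant immersion of $Z$ in a projective space. Take the closure of $Z$ and extend $\cC$ to an equivariant coherent sheaf on it. After blowing up a Fitting ideal, this sheaf becomes locally free modulo torsion. Finally, blow up the reduced boundary and take a functorial resolution of singularities \cite{kollar}. Each of these steps is projective, equivariant, and an isomorphism over $Z$.
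\end{proof}

Put $\ol{\cZ}=[\ol Z/\Gamma]$. The open immersion $j\co\cZ\to\ol{\cZ}$ is affine.

\subsection{Enlarging the ambient stack}

\begin{proposition}\label{P:enlarge}
There is a cartesian square
\[
\xymatrix{\cZ\ar[r]\ar[d]_j & \cX\ar[d]\\ \ol{\cZ}\ar[r]^i & \ol{\cX}}
\]
in which $\ol{\cX}$ is smooth and of finite type with affine stabilizers, $i$ is a closed immersion, and $\cX\to\ol{\cX}$ is an open immersion. A given retraction $\cX\to\cZ$ can be made to extend to a smooth retraction $\ol{\cX}\to\ol{\cZ}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a model of finite type.} Let $\cP$ be the pushout of $\ol{\cZ}\leftarrow\cZ\to\cX$ (Theorem~\ref{T:ferrand}). It is covered by the images of $\ol{\cZ}$ and $\cX$, so it is quasi-compact. The divisor $\Delta$ defines a morphism $\ol{\cZ}\to[\AA^1/\GG_m]$, which glues with the constant morphism from $\cX$ to the open point. So $\cP$ carries a line bundle with a section $t$ that cuts out $\Delta$ on $\ol{\cZ}$. The formula $\oh_{\cP}=\oh_{\ol{\cZ}}\times_{\oh_{\cZ}}\oh_{\cX}$ shows that $\cX\to\cP$ is an isomorphism onto $\{t\ne0\}$ and that $t$ is a nonzerodivisor. A retraction $\cX\to\cZ$ glues with the identity of $\ol{\cZ}$ to a retraction $\cP\to\ol{\cZ}$.

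Write $\cP=\varprojlim\cY_\lambda$ as after Theorem~\ref{T:approx}. For large $\lambda$, the line bundle, the section $t$ and the retraction descend to $\cY_\lambda$. The morphisms $\ol{\cZ}\to\cY_\lambda$ and $\cX\to\{t\neq0\}\subseteq\cY_\lambda$ are affine and of finite type, and they become closed immersions in the limit. So they are closed immersions for large $\lambda$. The second is schematically dominant, hence an isomorphism. We have found a stack $\cY$ of finite type with a Cartier divisor $\{t=0\}$, whose complement is $\cX$, and with a closed substack $\ol{\cZ}$ extending $\cZ$. Let $\cI$ be the ideal of $\ol{\cZ}$.

For a coherent module $\cF$ with $\cI\subseteq\cF\subseteq\cI[1/t]$, let $\cY[\cF]$ be the relative spectrum of the subalgebra $\oh_{\cY}[\cF]$ of $\oh_{\cY}[1/t]$. Let $\cI'$ be the ideal of $\oh_{\cY}[\cF]$ generated by $\cF$. In the sequence
\[
\oh_{\cY}/\cI\to\oh_{\cY}[\cF]/\cI'\to(\oh_{\cY}/\cI)[1/t]
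\]
the first map is surjective and the composite is injective. So $\cI'$ again defines $\ol{\cZ}$, and $\cY[\cF]$ has all the properties listed for $\cY$. The retraction pulls back to it.

\emph{Step 2: the conormal sheaf.} There is a surjection $\cI[1/t]\to(\cI/\cI^2)[1/t]=j_*\cC$. For large $a$, the submodule $\ol{\cC}(a\Delta)\subseteq j_*\cC$ contains the image of $\cI$. Choose $\cF$ as above with image exactly $\ol{\cC}(a\Delta)$, and replace $\cY$ by $\cY[\cF]$. The quotient of $\cI/\cI^2$ by its $t$-power torsion is now $\ol{\cC}(a\Delta)$. It is locally free of rank $s$, the codimension of $\cZ$ in $\cX$.

\emph{Step 3: smoothing.} Choose $c\ge1$ such that $t^c$ kills the torsion of $\cI/\cI^2$. We claim that $\cY'=\cY[t^{-c}\cI]$ is smooth along $\ol{\cZ}$. The construction commutes with smooth base change, so we can check this on a small affine chart $\Spec A\to\cY$ on which the line bundle is trivial. The ideal $I\subseteq A$ of $\ol{\cZ}$ is generated by elements $y_1,\dots,y_s$, lifting a basis of $I/I^2$ modulo torsion, and elements $z_l$ with $t^cz_l\in I^2$. In $A'=A[t^{-c}I]$, the ideal $I'$ is generated by the $t^{-c}y_l$ and the $t^{-c}z_l$. But
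\[
t^{-c}z_l\in t^{-2c}I^2\subseteq I'^2 ,
\]
so $I'/I'^2$ is generated by $s$ elements. Let $q$ be a closed point of the smooth scheme $\Spec A'/I'=\Spec A/I$, and let $d$ be the dimension of this scheme at $q$. The embedding dimension of $A'$ at $q$ is at most $d+s$. At the generic point of the component of $\Spec A'/I'$ through $q$, the element $t$ is invertible, so the local ring of $A'$ there has dimension $s$. Hence $A'$ has dimension at least $d+s$ at $q$, and it is regular at $q$.

Let $\ol{\cX}$ be the smooth locus of $\cY'$. It contains $\cX$ and $\ol{\cZ}$. If a retraction is given, we may assume that it is smooth on $\cX$, and we take the smooth locus of $\cY'\to\ol{\cZ}$ instead. Since $\cI\oh_{\cY'}\subseteq(t)$, the affine morphism $\cY'\to\cY$ sends every point outside $\cX$ into $\ol{\cZ}$. Thus every stabilizer of $\ol{\cX}$ is a subgroup of a stabilizer of $\cX$ or of $\ol{\cZ}$, and is affine.
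\end{proof}

\subsection{The tubular neighborhood}

\begin{proof}[Proof of Theorem~\ref{T:tubular}]
Let $i\co\ol{\cZ}\to\ol{\cX}$ be as in Proposition~\ref{P:enlarge}. Put $\cB=\ol{\cZ}$ if a retraction is given and $\cB=\Spec k$ otherwise. All morphisms to $\ol{\cX}$ below are over $\cB$, which will give $(*)$.

The complex $T=(\mathsf Li^*L_{\ol{\cX}/\cB})^\vee$ has two cohomology sheaves $\cT^{-1}$ and $\cT^0$, which we view as equivariant coherent sheaves on $\ol Z$. Choose a linearized very ample $\cL$ such that $\cT^0\otimes\cL$ is globally generated and
\[
H^q(\ol Z,\cT^{-1}\otimes\cL^m)=H^q(\ol Z,\cT^{0}\otimes\cL^m)=0\qquad(q\ge1,\ m\ge1).
\]
Since $\Gamma$ is linearly reductive, for every representation $F$ and every $m\geq 1$ we have
\begin{equation}\label{E:vanishing}
\begin{aligned}
\HH^1(\ol{\cZ},F\otimes T\otimes\cL^m)&=0,\\
\HH^0(\ol{\cZ},F\otimes T\otimes\cL^m)&=\bigl(F\otimes H^0(\ol Z,\cT^0\otimes\cL^m)\bigr)^\Gamma .
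\end{aligned}
\end{equation}
Apply the construction of \S\ref{S:negative} with
\[
E=H^0(\ol Z,\cT^0\otimes\cL),
\]
and put $\ol{\cV}=[\ol V/\Gamma]$. The ideal of $\ol{\cV}^{[m-1]}$ in $\ol{\cV}^{[m]}$ is $\Sym^mE^\vee\otimes\cL^m$.

The morphism $i$ has a trivial extension to $\ol{\cV}^{[1]}$, through the projection to $\ol{\cZ}$. By \eqref{E:vanishing}, all extensions are then classified by $(E^\vee\otimes E)^\Gamma$. Let $f_1$ be the one given by the identity of $E$. Its derivative along the fibers of $\ol{\cV}$ is the evaluation map $E\otimes\cL^{-1}\to\cT^0$, which is surjective. By \eqref{E:vanishing} again, $f_1$ extends to a compatible system $f_m\co\ol{\cV}^{[m]}\to\ol{\cX}$.

The stack $\hat{\cV}$ is of finite type over $\hat R$, so it is excellent. By Proposition~\ref{P:complete} and Tannaka duality, the $f_m$ come from a morphism $\hat f\co\hat{\cV}\to\ol{\cX}$. The functor that sends an $R$-algebra $R'$ to the set of isomorphism classes of morphisms $\ol{\cV}\otimes_RR'\to\ol{\cX}$ is locally of finite presentation. Artin approximation \cite[Cor.~2.2]{artin} gives an affine \'etale neighborhood $(U,u)\to(\Spec R,R_+)$ and a morphism
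\[
f\co\ol{\cV}\times_{\Spec R}U\to\ol{\cX}
\]
that agrees with $\hat f$ modulo $\fm_u^2$. We may assume that $u$ is the only point over $R_+$. Since $R_+$ vanishes on the zero section, the projection $\ol{\cV}\times_{\Spec R}U\to\ol{\cV}$ is an isomorphism over $\ol{\cV}^{[1]}$, and $f$ restricts there to $f_1$.

For $z\in\ol{\cZ}(k)$, the fiber $\cT^0\otimes k(z)$ is the tangent space at $i(z)$ to the fiber of $\ol{\cX}\to\cB$. The source of $f$ is smooth over $\cB$, and the derivative of $f$ surjects onto this space. So $f$ is smooth along the zero section.

Let $\cV=\ol{\cV}|_{\cZ}$, and let $\cW\subseteq\cV\times_{\Spec R}U$ be the open substack on which $f$ is smooth and takes values in $\cX$. It contains the zero section $\cZ$. The projection $g\co\cW\to\cV$ is an open immersion followed by a base change of $U\to\Spec R$, so it has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smooth}]
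The residual gerbe $\cZ=BG_x$ is locally closed in $\cX$. Choose an embedding $G_x\subseteq\GL_n$. Then $\cZ=[(\GL_n/G_x)/\GL_n]$, and $\GL_n/G_x$ is smooth and quasi-projective. Apply Theorem~\ref{T:tubular}. The vector bundle $\cV$ is $[V/G_x]$ for a representation $V$, and $\cW=[W/G_x]$ with $W$ quasi-affine and \'etale over $V$.
\end{proof}

\section{Proofs of Theorems~\ref{T:flat} and~\ref{T:sharp}}\label{S:p}

The characteristic of $k$ is now arbitrary. In \S\S\ref{S:free}--\ref{S:extend} we write $G=G_x$, and we put $\cB=BG$ if a retraction is given and $\cB=\Spec k$ otherwise. After shrinking $\cX$, we assume that it is of finite type and smooth over $\cB$. All morphisms to $\cX$ are over $\cB$.

\subsection{The free locus}\label{S:free}

\begin{lemma}\label{L:free}
There are a representation $V_1$ of $G$ and a nonzero invariant polynomial $e$ on $V_1$ such that $[\{e\neq0\}/G]$ is an affine scheme.
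\end{lemma}

\begin{proof}
Embed $G$ in $\GL_n$, and let $g\in G$ act on the space $M_n$ of matrices by right multiplication by $g^{-1}$. By Chevalley's theorem, $G$ is the scheme-theoretic stabilizer of a line $kv$ in a representation $E$ of $\GL_n$. So $\GL_n/G$ is locally closed in the projective space of $E$. Choose a homogeneous polynomial $F$ on $E$ whose nonvanishing locus in $\GL_n/G$ is nonempty and affine. For large $a$, the function $h(m)=\det(m)^aF(m\cdot v)$ is a polynomial on $M_n$ divisible by $\det$. Then $[\{h\neq0\}/G]$ is the chosen affine open subscheme, and $h(g\cdot m)=\psi(g)h(m)$ for a character $\psi$. Let $V_1=M_n\oplus k$, with $G$ acting on the last coordinate $s$ through $\psi^{-1}$, and let $e=hs$. The quotient $[\{e\ne0\}/G]$ is a $\GG_m$-torsor over an affine scheme.
\end{proof}

\begin{lemma}\label{L:spray}
Let $\Spec A$ be an affine scheme, smooth over $\cB$, and let $h\co\Spec A\to\cX$ be a morphism. Then there are variables $\xi=(\xi_1,\dots,\xi_l)$, an \'etale $A[\xi]$-algebra $C$ with $C/\xi C=A$, and a smooth morphism $\Spec C\to\cX$ that restricts to $h$ on $\xi=0$.
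\end{lemma}

\begin{proof}
Put $T=(\mathsf Lh^*L_{\cX/\cB})^\vee$. A choice of $l$ generators of the $A$-module $H^0(T)$ defines an extension $h_1$ of $h$ to $A[\xi]/(\xi)^2$. Since $\Spec A$ is affine, $h_1$ extends to all orders. The ring $A[[\xi]]$ is excellent \cite{KS}, so Tannaka duality gives a morphism $\Spec A[[\xi]]\to\cX$. The homomorphism $A[\xi]\to A[[\xi]]$ is regular. By Popescu's theorem \cite{popescu}, our morphism therefore factors through a smooth $A[\xi]$-algebra $A'$. The map $A'\to A[\xi]/(\xi)^2$ lifts to a map $A'\to C$, where $C$ is \'etale over $A[\xi]$ and $C/(\xi)^2C=A[\xi]/(\xi)^2$ \cite[Tag~07M7]{stacks}. The resulting morphism $\Spec C\to\cX$ extends $h_1$, so it is smooth along $\xi=0$. It becomes smooth everywhere after inverting an element of $1+\xi C$.
\end{proof}

\subsection{Extension across the boundary}\label{S:extend}

\begin{proposition}\label{P:extend}
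Let $\Spec B$ be a smooth affine $G$-scheme and put $\cS=[\Spec B/G]$. Let $t\in B^G$ be a nonzerodivisor such that $\cS_t=\{t\neq0\}$ is an affine scheme. Let $h\co\cS\to\cX$ be a morphism. Then there are variables $\xi'$, on which $G$ acts trivially, an equivariant \'etale $B[\xi']$-algebra $B'$ with an equivariant augmentation $B'\to B$ killing $\xi'$, and a morphism $f\co[\Spec B'/G]\to\cX$ such that
\begin{enumerate}
\item $f$ restricts to $h$ along the augmentation;
\item $f$ is smooth on $\{t\neq0\}$; and
\item on the divisor $\{t=0\}$, the morphism $f$ is isomorphic to the composite of $h$ with the projection to $\cS$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L:spray} to $\cS_t=\Spec A$. We obtain a smooth morphism $f^\circ\co\Spec C\to\cX$. Put $D=C\otimes_AB_t$ and $I=\xi D$. Then $[\Spec D/G]=\Spec C$ and $D=B_t\oplus I$. Consider the $G$-stable subring
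\[
P=B\oplus I=B\times_{B_t}D .
\]
This fiber product commutes with flat base change on $\cS$. Apply the affine case of Theorem~\ref{T:ferrand} to each term of the \v Cech nerve of a smooth affine presentation of $\cS$. By descent, $h$ and $f^\circ$ glue to a morphism $f\co[\Spec P/G]\to\cX$. Since $tI=I$, we have $P/tP=B/tB$. So $f$ satisfies (1)--(3).

It remains to replace $P$ by a suitable finitely generated subring. As $C=A[\xi]+(\xi)^2C$, we can choose generators $z_1,\dots,z_s\in(\xi)^2C$ of $C$ over $A[\xi]$. The $G$-stable subrings
\[
B_N=B[t^{-N}\xi,\,t^{-N}z]\subseteq D
\]
increase with $N$, have union $P$, and satisfy $B_N[1/t]=D$. Because $\cX$ is of finite presentation, $f$ descends to $[\Spec B_N/G]$ for large $N$, and (1)--(3) hold there once $N$ is large enough.

Put $\xi'=t^{-N}\xi$. We show that $B[\xi']\to B_N$ is \'etale for large $N$. Write $z_i=\sum c_{i\alpha\beta}\,\xi_\alpha\xi_\beta$ with $c_{i\alpha\beta}\in D$, and choose $a$ with $t^ac_{i\alpha\beta}\in B_0$ for all indices. For $N>a$,
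\[
t^{-N}z_i=t^{N-a}\sum(t^ac_{i\alpha\beta})\,\xi'_\alpha\xi'_\beta\in tB_N .
\]
So $B[\xi']\to B_N$ is surjective modulo $t$, and it is \'etale after inverting $t$. It is therefore unramified, and \'etale on a dense open subset. \'Etale-locally, an unramified morphism to a regular scheme is a closed immersion into a connected regular scheme. Such an immersion is an isomorphism if it is \'etale at one point. Hence $B'=B_N$ is \'etale over $B[\xi']$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
Let $(V_1,e)$ be as in Lemma~\ref{L:free}. We construct linear charts $f_r\co[W_r/G]\to\cX$, in which $W_r$ is affine and \'etale over the sum of $V_1^{r}$ and a trivial representation. Let $e_i$ denote $e$ on the $i$th copy of $V_1$. We will arrange that
\begin{equation}\label{E:flat}
f_r\text{ is flat outside }\{e_1=\dots=e_r=0\}.
\end{equation}

Start with $W_0=\Spec k$ and the inclusion $f_0\co BG\to\cX$. Given $f_{r-1}$, apply Proposition~\ref{P:extend} to $\Spec B=W_{r-1}\times V_1$, with $t=e_r$ and with $h$ the composite of $f_{r-1}$ and the first projection. This is allowed because $\cS_t$ is affine over the affine scheme $[\{e\neq0\}/G]$. We obtain $W_r=\Spec B'$ and $f_r$. The base point is the image of $(w_{r-1},0)$ under the augmentation.

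Where $e_r\neq0$, the morphism $f_r$ is smooth. The Cartier divisor $\{e_r=0\}$ is flat over $[W_{r-1}/G]$, and on it $f_r$ factors through $f_{r-1}$. Consider a point of this divisor at which some $e_i$ with $i<r$ is nonzero. By induction, the restriction of $f_r$ to the divisor is flat there, so its fiber has the expected dimension. The fiber of $f_r$ has dimension at most one more, which is the expected dimension for $f_r$. A morphism between smooth stacks is flat wherever its fibers have the expected dimension. This proves \eqref{E:flat}.

Now choose a smooth surjection $U\to\cX$ from a scheme of pure dimension $d$, and take $r\ge\max(d,1)$. Let $Y$ be a connected scheme, smooth over $[W_r/G]\times_{\cX}U$. Then $Y\to U$ is a morphism of smooth schemes, flat outside a closed subset of codimension at least $r$. Each component of a fiber either meets the flat locus or lies in this subset. In both cases it has codimension at least $d$. So $Y\to U$ is flat, and hence $f_r$ is flat. It is smooth on the dense open substack $\{e_r\ne0\}$.
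\end{proof}

\subsection{The obstruction in characteristic $p$}
The fixed locus of a subgroup in a representation is a linear subspace, and it contains all traces. We construct an action whose fixed locus is too small to receive it.

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
The group $G$ contains a subgroup $C$ isomorphic to $\alpha_p$ or $\ZZ/p\ZZ$. Indeed, if $G$ contains no $\alpha_p$, then $G^0$ is diagonalizable, and $p$ divides the order of $G/G^0$ by Nagata's theorem \cite[IV, \S3, 3.6--3.7]{DG}. As $G^0(k)$ is uniquely $p$-divisible, $G(k)$ then has an element of order $p$.

Representations of $C$ are modules over $k[\delta]/(\delta^p)$, and invariants are the kernel of $\delta$. Put $\tau=\delta^{p-1}$. For every representation $M$, the subspace $\tau M$ lies in $M^C$ and is killed by every $C$-invariant linear form.

\emph{The example.} Since $G\to G/C$ is a $C$-torsor of affine schemes, $k[G]$ is a free $k[\delta]/(\delta^p)$-module. So $1=\tau\varphi$ for some $\varphi\in k[G]$. Let $F\subseteq k[G]$ be the subrepresentation of $G$ generated by $\varphi$, and let $\lambda$ be a linear form on $F$ with $\lambda(1)=1$. Put
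\[
\nu=\textstyle\prod_{\sigma\in C}\lambda\circ\sigma\quad\text{if }C=\ZZ/p\ZZ,\qquad \nu=\lambda^p\quad\text{if }C=\alpha_p .
\]
Then $\nu\in\Sym^pF^\vee$ is $C$-invariant and equals $\lambda^p$ on $F^C$. Let $M=(\Sym^pF^\vee)^\vee$ and let $q\co F\to M$ be evaluation, an equivariant map of degree $p$. Define
\[
Y_1=\{(v,u)\in F\times\Hom_k(F,M)\;:\;u(1)=q(v)\}.
\]
This is an affine space on which $G$ acts, fixing the origin, and $T_0Y_1\to F$ is surjective. If a $k$-point $(v,u)$ is fixed by $C$, then $u$ commutes with $\tau$, so
\[
\lambda(v)^p=\nu(v)=\langle u(1),\nu\rangle=\langle\tau u(\varphi),\nu\rangle=0 .
\]
Choose an embedding $G\subseteq\GL_n$ and an integer $m>(p+1)n^2$. Let $Y=Y_1^m$, and let $\lambda_i$ be the function $\lambda(v)$ on the $i$th factor. Each $\lambda_i$ vanishes on $(Y^C)_{\mathrm{red}}$.

\emph{The contradiction.} Suppose that $f\co[W/G]\to[Y/G]$ is a smooth linear chart at the origin, with representation $V$. On normal spaces, $f$ induces an equivariant surjection $V\to T_0Y$, hence an equivariant surjection $V\to F^m$. It maps $\tau V$ onto $\tau F^m$. Since $1\in\tau F$, the forms $\lambda_1,\dots,\lambda_m$ are linearly independent on $V^C$.

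Write $[Y/G]=[Y'/\GL_n]$ with $Y'=\GL_n\times^GY$. Here $Y$ is the fiber of $Y'\to\GL_n/G$ over the base point, and the orbit $O$ of the origin is a section. The morphism $f$ is given by a $G$-equivariant $\GL_n$-torsor on $W$ together with a map to $Y'$. Trivialize the torsor over $\Spec\hat{\oh}_{W,w}=\Spec\hat{\oh}_{V,0}$, extending its given trivialization at $w$, and restrict to $D=\Spec\hat{\oh}_{V^C,0}$. We obtain a homomorphism $\rho\co C_D\to\GL_{n,D}$ and a point $y\in Y'(D)$ fixed by $\rho$. At the closed point, $\rho$ is the inclusion and $y$ is the origin.

Let $\Sigma\subseteq D$ be the closed subscheme on which $\rho$ is the inclusion and $y$ lies in $Y$. It is nonempty and is defined by at most $pn^2+n^2$ equations. So it has codimension at most $(p+1)n^2$. Also $y(\Sigma)\subseteq Y^C$.

Extend $\lambda_i$ to a function $\lambda_i'$ on a neighborhood of the origin in $Y'$, vanishing on $O$. The differential of $\lambda'_i\circ y$ depends only on the map of normal spaces, so it is the linear form $\lambda_i$ on $V^C$ considered above. Thus the $\lambda'_i\circ y$ cut out a subscheme of codimension $m$ in $D$. This subscheme contains $\Sigma_{\mathrm{red}}$. It follows that $m\le(p+1)n^2$, contrary to the choice of $m$.
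\end{proof}

\section{Applications}\label{S:applications}

\subsection{Generalization of Luna's slice theorem}\label{A:luna}
Luna's theorem \cite{luna} and its extension \cite[Thm.~4.5]{AHR} require a linearly reductive stabilizer. With smooth slices in place of \'etale ones, no condition on the orbit or its stabilizer is needed.

\begin{theorem}\label{T:luna}
Let a smooth affine algebraic group $G$ act on a quasi-separated algebraic space $X$, locally of finite type over $k$. Let $x\in X(k)$ be a smooth point with stabilizer $H$. Then there are a representation $V$ of $H$, a quasi-affine $H$-scheme $W$ with a fixed point $w$, and $H$-equivariant morphisms
\[
\xymatrix@C+3mm{(V,0)&(W,w)\ar[l]_-{\text{\'etale}}\ar[r]^-{\phi}&(X,x)}
\]
such that $\phi$ and the induced morphism $G\times^HW\to X$ are flat. In characteristic zero, both can be taken to be smooth.
\end{theorem}

\begin{proof}
The residual gerbe of $[X/H]$ at $x$ is $BH$, and the structure morphism $[X/H]\to BH$ is a retraction. Apply Theorem~\ref{T:flat} or Theorem~\ref{T:smooth}, together with $(*)$. A morphism $[W/H]\to[X/H]$ over $BH$ is the same as an equivariant morphism $W\to X$. Finally, $G\times^HX\to X$ is smooth with fiber $G/H$.
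\end{proof}

In particular, in characteristic zero there is an $H$-stable subring of $k[[V]]$, generated by part of a system of formal coordinates, that is equivariantly isomorphic to $\hat{\oh}_{X,x}$.

\subsection{Existence of linear equivariant versal deformations}\label{A:versal}
Rim \cite{rim} showed that the action of a linearly reductive group extends to the formal miniversal deformation. This fails for non-reductive groups: Doan \cite{doan} showed that it fails for the automorphism group of the Hirzebruch surface $\mathbb F_2$. For unobstructed objects, versal deformations always admit such an extension, and the action on the base is linear in \'etale coordinates.

\begin{corollary}\label{C:versal}
Suppose that $k$ has characteristic zero. Let $\cM$ be a moduli stack that is algebraic, locally of finite type over $k$, and has affine stabilizers. Let $\eta\in\cM(k)$ be an object with unobstructed deformations. Then $\eta$ has a versal deformation over a pointed scheme $(W,w)$ such that
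\begin{enumerate}
\item the full group $\Aut(\eta)$ acts on $W$ and on the family, fixing $w$ and extending its action on $\eta$; and
\item $(W,w)$ is equivariantly \'etale over $(V,0)$ for a representation $V$ of $\Aut(\eta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The stack $\cM$ is smooth at $\eta$. A morphism $[W/\Aut(\eta)]\to\cM$ is an equivariant family over $W$, and this family is versal if the morphism is smooth. So the statement is Theorem~\ref{T:smooth}.
\end{proof}

This applies to every Fano manifold, and to every coherent sheaf or principal bundle on a smooth projective curve, with no stability condition.

\subsection{Extension of vector bundles}\label{A:bundles}

\begin{corollary}
In the setting of Theorem~\ref{T:tubular}, the inclusion $\cZ\to\cX$ factors as a closed immersion $\cZ\to\cW$ followed by a smooth morphism $\cW\to\cX$, where $\cZ\to\cW$ has a quasi-affine retraction. In particular, every vector bundle and every principal bundle on $\cZ$ extends to $\cW$, and $\cW$ has the resolution property.
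\end{corollary}

\begin{proof}
The retraction is $\cW\to\cV\to\cZ$, and bundles extend by pulling back along it. The stack $\cZ$ has the resolution property because $Z$ has a linearized ample line bundle. This property passes to the source of a quasi-affine morphism.
\end{proof}

\end{document}
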